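\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\Pq}{\mathcal{P}_q(\R^d)}
\newcommand{\hel}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\tt Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\title{Sharp stability of the Sobolev and Gagliardo--Nirenberg inequalities for arbitrary norms via the Monge--Kantorovich theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Along the doubly degenerate parabolic equation
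\[
\frac{\partial\rho}{\partial t}=\dv\Big\{\rho\,\nabla c^\star\big[\nabla F'(\rho)\big]\Big\},
\]
with a power cost $c$ and a fast diffusion energy $F$, the dissipation is bounded below by a sharp $L^p$ Sobolev or Gagliardo--Nirenberg inequality. We prove that the deficit in this inequality is comparable to a gradient distance from the Barenblatt profiles. This holds for every norm on $\R^d$, with computable constants that do not depend on the norm. For the Euclidean Sobolev inequality, we obtain the theorem of Figalli and Zhang with a computable constant for every $1<p<d$. The proof uses no spectral analysis and no symmetrization. A single step of the variational scheme, with the step size as a parameter, reduces the problem to a local one, which is solved by a rigidity estimate for optimal maps. As an application, solutions approach the Barenblatt profiles at an explicit rate in the gradient distance.
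\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{pde}
\frac{\partial\rho}{\partial t}=\dv\Big\{\rho\,\nabla c^\star\big[\nabla F'(\rho)\big]\Big\}\quad\mbox{on }(0,\infty)\times\R^d .
\end{equation}
Here $F(\rho)=\rho^m/(m-1)$, the cost $c(z)$ is a positive multiple of $\|z\|^q$, and $\|\cdot\|$ is an arbitrary norm with dual norm $\|\cdot\|_*$. Otto \cite{O} and Agueh \cite{A} constructed solutions of such equations by minimizing, step after step, the energy $\int F(\rho)$ plus a transport cost; see \cite{CS} for recent developments. After existence and uniqueness, the third question raised in \cite{A} is that of convergence to equilibrium. It leads to lower bounds for the dissipation of the energy, and these turned out to be the sharp Sobolev and Gagliardo--Nirenberg inequalities \cite{A2,AGK,CNV,DD1,DD2}.

We consider the displacement convex fast diffusion range. With $1<p<\infty$ and $\frac1p+\frac1q=1$, it is described by
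\begin{equation}\label{range}
m=\frac1q+\frac1r,\qquad p<r<\infty,\qquad r\le p^*:=\frac{dp}{d-p}\ \mbox{ if }p<d .
\end{equation}
Set $s:=rm$ and $N:=1/(1-m)$. Then $p<s<r$ and $N\ge d$, and $N=d$ exactly when $r=p^*$. For the Euclidean norm, and up to the unit of time, this range contains
\begin{itemize}
\item the fast diffusion equation $\partial_t\rho=\Delta\rho^m$, with $1-\frac1d\le m<1$ and $m>\frac12$;
\item the $p$-Laplacian equation $\partial_t\rho=\Delta_p\rho$, with $\frac{2d+1}{d+1}\le p<2$;
\item the equation $\partial_t\rho=\Delta_p\rho^n$, with $n=m-\frac{p-2}{p-1}$ and $m$ as in (\ref{range}).
\end{itemize}
If $\rho=u^r$, the energy is a multiple of $\int u^s$ and the dissipation is a multiple of $\int\|\nabla u\|_*^p$. The Barenblatt profiles of (\ref{pde}) are the $r$-th powers of the functions
\begin{equation}\label{prof}
v(x)=a\,\big(1+b\,\|x-x_0\|^q\big)^{-p/(r-p)},\qquad a,b>0,\quad x_0\in\R^d .
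\end{equation}
Let $\M(u)$ be the set of those $v$ for which $\int v^r=\int u^r$ and, if $N>d$, also $\int v^s=\int u^s$. The \emph{deficit}
\[
\delta(u):=\frac{\int\|\nabla u\|_*^p}{\int\|\nabla v\|_*^p}-1
\]
does not depend on the choice of $v\in\M(u)$. The inequality $\delta(u)\ge0$ is the sharp Sobolev inequality of Aubin and Talenti \cite{Au,T} when $N=d$, and the sharp Gagliardo--Nirenberg inequality of Del Pino and Dolbeault \cite{DD1} when $N>d$. It was proved for all norms by Cordero-Erausquin, Nazaret and Villani \cite{CNV}.

Brezis and Lieb \cite{BL} asked whether the deficit controls the distance to the extremals. For the Euclidean Sobolev inequality, Bianchi and Egnell \cite{BE} gave the answer when $p=2$. For $p\neq2$, after the works \cite{CFMP,FN}, the optimal exponent was found by Figalli and Zhang \cite{FZ}. The proofs in \cite{BE,FZ} combine a spectral analysis of the linearized problem with compactness, and give no value for the constant. Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} obtained an explicit constant, with the optimal dependence on $d$, by tools that are specific to $p=2$. For the Euclidean Gagliardo--Nirenberg inequalities we refer to \cite{BDNS,CF,Se} when $p=2$, and to \cite{Ng}, where the exponent is not optimal, for general $p$. For arbitrary norms, Figalli, Maggi and Pratelli \cite{FMP1,FMP2} settled the case $p=1$ by mass transportation. When $p>1$ and the norm is not smooth, there is no linearized operator to analyze.

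This leaves three questions for $p>1$. Does sharp stability hold for every norm? Does it hold in the whole range (\ref{range})? Can the constant be computed when $p\ne2$? We answer all three affirmatively. For $v$ as in (\ref{prof}), put $e(x):=(x_0-x)/\|x_0-x\|$ and
\begin{eqnarray*}
\Rem(u|v)&:=&\frac{\int\big[\|\nabla u\|_*^p-\|\nabla v\|_*^p-p\|\nabla v\|_*^{p-1}\langle e,\nabla u-\nabla v\rangle\big]}{\int\|\nabla v\|_*^p}\\
&&+\ \frac{\int(u^{r/2}-v^{r/2})^2}{\int v^r}+(N-d)\,\frac{\int(u^{s/2}-v^{s/2})^2}{\int v^s},
\end{eqnarray*}
the last term being omitted if $N=d$. The first integrand is nonnegative: it is the gap between the convex function $\|\cdot\|_*^p$ and a supporting affine function at $\nabla v$. We prove in Theorem \ref{main} that
\begin{equation}\label{mainineq}
\kappa\inf_{v\in\M(u)}\Rem(u|v)\ \le\ \delta(u)\ \le\ \frac1\kappa\inf_{v\in\M(u)}\Rem(u|v),
\end{equation}
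where $\kappa>0$ is computable and depends only on $d$, $p$ and $r$. Since the estimate is two-sided, the remainder is optimal up to the constant. Corollary \ref{eucl} is the resulting constructive form of \cite{FZ}, and Theorem \ref{flow} is the application to (\ref{pde}). We make no attempt to optimize $\kappa$. The logarithmic Sobolev and slow diffusion cases $r\le p$ are not treated.

The proof has four steps.\\
{\bf Step 1.} One step of the scheme of \cite{A} does not increase the deficit, whatever its size $h$ (Proposition \ref{onestep}). As $h$ runs from $0$ to $\infty$, the rescaled minimizer moves continuously from the given density to a Barenblatt profile (Proposition \ref{path}). So it is enough to treat densities close to the profiles.\\
{\bf Step 2.} Let $u^r$ be at Hellinger distance $\eps$ from $v^r$. We truncate $u$ between $v/2$ and $2v$ at a cost of order $\eps^{2/m}$, which is negligible compared with $\eps^2$. We also show that the region far from the origin carries only a small fraction of the distance (Lemma \ref{trunc}).\\
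{\bf Step 3.} We transport the truncated density to $v^r$. The deficit controls the trace-free part of the differential of the Brenier map. On a large ball, this forces the map to be close to a homothety, with the optimal exponent (Lemma \ref{rigid}).\\
{\bf Step 4.} Steps 2 and 3 give local stability (Proposition \ref{local}), and Step 1 makes it global.

Several ideas are borrowed. The passage from local to global stability along a deformation, and the cutting of a function at levels of its ratio to an extremal, come from \cite{DEFFL}, where the deformation is made of rearrangements. A nonlinear flow is used for a related purpose in \cite{BDNS}. That a proximal step decreases the slope of a geodesically convex functional is a general principle \cite{AGS}; the concavity to which we apply it goes back to McCann \cite{Mc2}, see also \cite{ST}. Identity (\ref{exp2}) is Picone's identity \cite{AH}. Inequality (\ref{amgm}) is the argument of \cite{CNV}, and the idea of exploiting its arithmetic-geometric gap is that of \cite{FMP1}.

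\bigskip
\noindent{\bf\large Notations}
\begin{itemize}
\item $|\cdot|$ is the Euclidean norm, the Frobenius norm or Lebesgue measure. $B_R$ is the Euclidean ball of radius $R$ centered at $0$.
\item $C$ denotes positive constants that depend only on $d,p,r$, and $C_R$ may also depend on $R$. All of them can be computed from the proofs.
\item Functions $u\ge 0$ and densities $\rho$ with the same indices are related by $\rho=u^r$.
\item $X$ is the set of $u\ge0$ with $u\in L^r$ and $\nabla u\in L^p$, and with $u\in L^s$ if $N>d$. Lipschitz functions with compact support are dense in $X$.
\item $\Pq$ is the set of probability measures $\nu$ such that $M(\nu):=(\int\|x\|^q\,d\nu)^{1/q}<\infty$, and $W$ is the $q$-Wasserstein distance associated with $\|\cdot\|$.
\item $\hel(\rho,\rho'):=\|\sqrt\rho-\sqrt{\rho'}\|_{L^2}$ is the Hellinger distance.
\end{itemize}

\noindent{\bf\large Definitions}

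\medskip
\noindent{\bf Cost and profile.} From now on,
\[
c(z):=\frac Nr\|z\|^q,\qquad \beta(x):=(1+\|x\|^q)^{-N},\qquad v:=\beta^{1/r}.
\]
Thus $c^\star(\xi)=\|\xi\|_*^p/(p\gamma)$ with $\gamma:=(Nq/r)^{p-1}$. The number $N':=q(N-1)=N+qN/r$ is larger than $d$, so that $v^s=\beta^m$ is integrable. Let $\M$ be the set of densities $\lambda^d\beta(\lambda x+a)$ with $a\in\R^d$, where $\lambda>0$ is arbitrary if $N=d$, and $\lambda=1$ if $N>d$.

\medskip
\noindent{\bf Energy and slope.} If $\nu\in\Pq$ has absolutely continuous part $\rho$, we set $E(\nu):=\int F(\rho)=-N\int\rho^m$. For a probability density $\rho$ we set
\[
U(\rho):=\Big(\int\rho^m\Big)^{N/d},\qquad D(\rho):=s^p\int\|\nabla u\|_*^p,\qquad
\sigma(\rho):=\frac1d\Big(\int\rho^m\Big)^{N/d-1}D(\rho)^{1/p}.
\]
When $\rho>0$ we have $D(\rho)=\int\rho\|\nabla F'(\rho)\|_*^p$. The slope $\sigma$ is invariant under mass preserving dilations.

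\bigskip
\noindent{\bf\large Assumptions}

\medskip
\noindent We always assume $d\ge2$ and (\ref{range}). We refer to two conditions on the norm.
\begin{description}
\item[(HN1)] $\int\beta=1$ and $C^{-1}|x|\le\|x\|\le C|x|$.
\item[(HN2)] $c$ is strictly convex and of class $C^1$.
\end{description}
Inequality (\ref{mainineq}) is invariant under linear changes of variables. By John's theorem, (HN1) is therefore no restriction, and we assume it throughout. Under (HN1), the integrals of $v^s$ and $\|\nabla v\|_*^p$ depend only on $d,p,r$. Condition (HN2) is used only in Section 2 and Theorem \ref{flow}.

We call $u\in X$ \emph{normalized} if $\int u^r=1$ and, when $N>d$, $\int u^s=\int v^s$. Any nonzero $u\in X$ can be normalized by a multiplication and a dilation, and this does not affect (\ref{mainineq}). For normalized $u$, the $r$-th powers of the elements of $\M(u)$ form the set $\M$. For every $u\in X$ with $\int u^r=1$,
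\begin{equation}\label{deltasigma}
1+\delta(u)=\big(\sigma(\rho)/\sigma(\beta)\big)^p .
\end{equation}

\section{Calculus of variations on $\Pq$}

In this section (HN2) holds. Given a density $\rho_0$ and $h>0$, we study the problem
\[
(P):\qquad \inf\Big\{\frac Nr\,h^{1-q}\,W(\rho_0,\nu)^q+E(\nu):\ \nu\in\Pq\Big\},
\]
which is one step of the scheme for (\ref{pde}).

\subsection{Energy inequality}

We need a dimensional form of the energy inequality of \cite{A}. In the next lemma, $U$, $D$ and $\sigma$ are computed with integrals over $\Omega$.

\begin{lemma}\label{energy}
Let $\rho_0,\rho_1$ be probability densities on a ball $\Omega$, with $\rho_1$ Lipschitz and bounded away from zero. Let $S$ be the $c$-optimal map from $\rho_1$ to $\rho_0$. Then
\begin{equation}\label{en}
U(\rho_0)\le U(\rho_1)-\frac1d\Big(\int_\Omega\rho_1^m\Big)^{N/d-1}\int_\Omega\langle S(y)-y,\nabla\rho_1^m\rangle\,dy .
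\end{equation}
In particular, $U(\rho_0)\le U(\rho_1)+\sigma(\rho_1)W(\rho_0,\rho_1)$.
\end{lemma}
\pf Let first $S$ be optimal for a regular cost, as in Proposition \ref{known}(ii). The Jacobian equation, the arithmetic-geometric inequality and Jensen's inequality give
\[
\int\rho_0^m=\int\rho_1^m(\det\nabla S)^{1/N}\le\int\rho_1^m\Big(\frac{\dv S}d\Big)^{d/N}\le\Big(\int\rho_1^m\Big)^{1-d/N}\Big(\int\rho_1^m\,\frac{\dv S}d\Big)^{d/N}.
\]
We raise this to the power $N/d$ and use (\ref{divS}) with $\xi=\rho_1^m$. This proves (\ref{en}) for regular costs, and the approximation in Proposition \ref{known}(ii) gives it for $c$. The last assertion follows from $\nabla\rho_1^m=\rho_1\nabla F'(\rho_1)$ and H\"older's inequality. \qed

\subsection{The minimizer for $(P)$}

\begin{prop}\label{onestep}
(One step decreases the slope.) Let $\rho_0\in\Pq$ be a bounded density with $D(\rho_0)<\infty$. Then $(P)$ has a unique minimizer. It is a bounded density $\rho_1$, and with $w:=W(\rho_0,\rho_1)$ we have
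\begin{equation}\label{three}
\sigma(\rho_1)\le\sigma(\rho_0),\qquad U(\rho_1)\ge U(\rho_0)+\sigma(\rho_1)\,w,\qquad w\ge\frac h\gamma\,D(\rho_1)^{1/q}.
\end{equation}
\end{prop}
\pf {\bf Step 1.} {\sl The problem on a ball.} Let $\rho_0$ be Lipschitz and bounded away from zero on a ball $\Omega$, and let $\rho_1$ be the minimizer among densities on $\Omega$, given by Proposition \ref{known}(i). We have $\|\nabla c^\star(\xi)\|=\|\xi\|_*^{p-1}/\gamma$ and $\langle\nabla c^\star(\xi),\xi\rangle=\|\xi\|_*^p/\gamma$. Hence (\ref{EL}) gives
\[
w=\frac h\gamma D(\rho_1)^{1/q},\qquad \int_\Omega\langle S(y)-y,\nabla\rho_1^m\rangle\,dy=w\,D(\rho_1)^{1/p}.
\]
We apply Lemma \ref{energy} twice, the second time with $\rho_0$ and $\rho_1$ exchanged, and obtain
\[
\sigma(\rho_1)\,w\le U(\rho_1)-U(\rho_0)\le\sigma(\rho_0)\,w .
\]
If $w=0$, then $\rho_1=\rho_0$. In either case (\ref{three}) holds on $\Omega$.

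\noindent{\bf Step 2.} {\sl The problem on $\R^d$.} Let $(\eta_j)$ be standard mollifiers. On $B_j$ put $u_0^j:=a_j(u_0*\eta_j+e^{-j})$, where $a_j\to1$ makes $\rho_0^j$ a probability density. Then $\rho_0^j\to\rho_0$ in $L^1((1+\|x\|^q)dx)$, and $U(\rho_0^j)$ and $D(\rho_0^j)$, computed on $B_j$, tend to $U(\rho_0)$ and $D(\rho_0)$.

Let $\rho_1^j$ be the minimizers of Step 1. They are uniformly bounded. Their moments are bounded too, by comparison with $\rho_0^j$ and by (\ref{coerc}). So a subsequence converges narrowly to a bounded density $\rho_1\in\Pq$.

Given $\nu\in\Pq$, let $\nu^j$ be the normalized restriction of $\nu*\eta_j$ to $B_j$. Then $W(\nu^j,\nu)\to0$, and $\limsup E(\nu^j)\le E(\nu)$ by Fatou's lemma. Both terms of $(P)$ are lower semicontinuous along the subsequence, by Lemma \ref{lsc}. Comparing $\rho_1^j$ with $\nu^j$ therefore shows that $\rho_1$ is a minimizer. The choice $\nu=\rho_1$ shows that each of the two terms converges. By Lemma \ref{lsc}, $\rho_1^j\to\rho_1$ in $L^1$. Consequently $D(\rho_1)\le\liminf D(\rho_1^j)$, and (\ref{three}) passes to the limit.

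Finally, $W(\rho_0,\cdot)^q$ is convex and $F$ is strictly convex. So every minimizer has absolutely continuous part $\rho_1$, and hence equals $\rho_1$. \qed

\subsection{A path to the Barenblatt profile}

If $\nu\in\Pq$ has absolutely continuous part $\rho$, then
\begin{equation}\label{gibbs}
\int c\,d\nu+\frac1sE(\nu)=\frac Nr\Big[\int\beta^{m-1}\,d\nu-\frac1m\int\rho^m-1\Big].
\end{equation}
Pointwise minimization shows that $\beta$ is the only minimizer of (\ref{gibbs}).

\begin{prop}\label{path}
Let $u_0$ be normalized and Lipschitz with compact support. There are normalized functions $u^\tau$, $0\le\tau\le1$, such that $\tau\mapsto\rho^\tau$ is continuous in $L^1$, $u^0=u_0$, $u^1=v$, and $\delta(u^\tau)\le\delta(u_0)$ for $\tau<1$.
\end{prop}
\pf Let $\mu_\tau$ be the image of $\rho_0$ under $x\mapsto(1-\tau)x$, and set
\[
\Phi_\tau(\nu):=\frac Nr\,W(\mu_\tau,\nu)^q+\frac\tau s\,E(\nu).
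\]
This functional has a unique minimizer $\nu_\tau$, which is a density. Indeed $\nu_0=\rho_0$, and $\nu_1=\beta$ by (\ref{gibbs}). For $0<\tau<1$ we use Proposition \ref{onestep} with $h^{q-1}=\tau/s$, which also gives $\sigma(\nu_\tau)\le\sigma(\mu_\tau)=\sigma(\rho_0)$. By (\ref{coerc}), the moments $M(\nu_\tau)$ are bounded.

Let $\tau_j\to\tau$. If $\tau>0$, lower semicontinuity shows that every narrow limit point of $(\nu_{\tau_j})$ minimizes $\Phi_\tau$, and that $\Phi_{\tau_j}(\nu_{\tau_j})\to\Phi_\tau(\nu_\tau)$. Hence $\nu_{\tau_j}\to\nu_\tau$ narrowly and $E(\nu_{\tau_j})\to E(\nu_\tau)$. If $\tau=0$, we compare $\nu_{\tau_j}$ with $\mu_{\tau_j}$. This gives $W(\mu_{\tau_j},\nu_{\tau_j})\to0$ and $E(\nu_{\tau_j})\le E(\mu_{\tau_j})\to E(\rho_0)$, and the same two conclusions follow. By Lemma \ref{lsc}, $\nu_\tau$ is continuous in $L^1$.

If $N=d$, we take $\rho^\tau=\nu_\tau$. If $N>d$, we take the dilate $\rho^\tau$ of $\nu_\tau$ with $E(\rho^\tau)=E(\beta)$. The dilation factor is continuous in $\tau$, and equals $1$ at both ends. The bound on $\delta$ follows from (\ref{deltasigma}). \qed

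\section{Stability of the Barenblatt profiles}

We now drop (HN2). For $u\in X$ we set
\[
\D(u):=J(u)-J(v),\qquad J(u):=\int\Big[c^\star(\nabla u)+\frac{N-d}s\,u^s-\frac Nr\,u^r\Big].
\]
For normalized $u$ we have $\D(u)=\delta(u)\int c^\star(\nabla v)$. The functional $\D$ and the distance $\hel$ are invariant under the translations, and for $N=d$ the dilations, that generate $\M$. The distance $\hel(\rho,\M)$ is attained, because $\int\sqrt{\rho\beta'}$ is a positive continuous function of $\beta'\in\M$ that tends to $0$ when the parameters of $\beta'$ leave every compact set.

Let $X_0$ be the set of locally Lipschitz $u\in X$ such that $u/v$ is bounded. It is dense in $X$, it is invariant under the same transformations, and it contains the $r$-th roots of the elements of $\M$.

\subsection{Two expansions of the deficit}

Put $z:=-v^{s-1}x$. Direct computation gives, almost everywhere,
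\begin{equation}\label{z1}
\nabla v\in\partial c(z),\qquad\langle z,\nabla v\rangle=q\,c(z),\qquad c(z)=\frac{c^\star(\nabla v)}{q-1}=\frac Nr\,(v^s-v^r),
\end{equation}
\begin{equation}\label{z2}
\dv z=(N-d)v^{s-1}-Nv^{r-1},\qquad\dv(vz)=(N'-d)v^s-N'v^r .
\end{equation}
Write $f:=u/v$. By Young's inequality, the functions
\begin{eqnarray*}
B(u)&:=&c^\star(\nabla u)+c(z)-\langle z,\nabla u\rangle,\\
\Pi(u)&:=&c^\star(\nabla u)+c(f^{p-1}z)-\langle f^{p-1}z,\nabla u\rangle
\end{eqnarray*}
are nonnegative. The function $p\gamma B(u)$ is the first integrand in $\Rem(u|v)$, and $\Pi(u)$ vanishes wherever $\nabla f=0$. For $a>b\ge1$ let
\[
\Theta_{a,b}(t):=\frac{t^a-1}a-\frac{t^b-1}b,\qquad t\ge0 .
\]
This function decreases on $[0,1]$ and increases on $[1,\infty)$. It is bounded above and below by positive multiples of $(t^{a/2}-1)^2$.

\begin{lemma}\label{expand}
For $u\in X$ and for $u\in X_0$, respectively,
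\begin{eqnarray}
\D(u)&=&\int B(u)+(N-d)\int v^s\,\Theta_{s,1}(f)-N\int v^r\,\Theta_{r,1}(f),\label{exp1}\\
\D(u)&=&\int\Pi(u)+(N-d)\int v^s\,\Theta_{s,p}(f)-N\int v^r\,\Theta_{r,p}(f).\label{exp2}
\end{eqnarray}
\end{lemma}
\pf By (\ref{z1}), $B(u)=c^\star(\nabla u)-c^\star(\nabla v)-\langle z,\nabla(u-v)\rangle$. Since $z\in L^q$, we may integrate by parts, and (\ref{z2}) gives (\ref{exp1}). Next,
\[
\Pi(u)=c^\star(\nabla u)-(q-1)f^pc(z)-\frac1p\langle vz,\nabla f^p\rangle .
\]
As $f$ is bounded and $|vz|\le|x|v^s$ with $v^s\in L^1$, there is no boundary term at infinity. Using $\dv(vz)=v\dv z+qc(z)$, we find
\[
\int\Pi(u)=\int c^\star(\nabla u)+\frac1p\int f^p\,v\dv z .
\]
Subtracting the same identity for $u=v$, and using (\ref{z2}), we get (\ref{exp2}). \qed

\subsection{Truncation and tails}

\begin{lemma}\label{trunc}
Let $u\in X_0$ with $\int u^r=1$. Put $\eps:=\hel(\rho,\beta)$, and assume that $\D(u)\le\eps^2$. Let $\tilde u:=\max\{v/2,\min\{u,2v\}\}$. Then
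\begin{equation}\label{tr1}
\int_{\{\tilde u\ne u\}}(u^r+v^r)\le C\eps^{2/m},\qquad\D(\tilde u)\le\D(u)+C\eps^{2/m},
\end{equation}
and for every $R\ge1$,
\begin{equation}\label{tail}
\big\|\sqrt\rho-\sqrt\beta\big\|_{L^2(\R^d\setminus B_R)}\le C\big(R^{-q/2}+\eps^{1/m-1}\big)\,\eps .
\end{equation}
\end{lemma}
\pf Note that $\eps\le\sqrt2$. By Lemma \ref{expand},
\begin{equation}\label{apriori}
\int B(u)+\int\Pi(u)+(N-d)\int v^s\,\Theta_{s,1}(f)\le C\eps^2 .
\end{equation}
Put $\tilde f:=\tilde u/v$. Almost everywhere, $\Pi(\tilde u)$ equals $\Pi(u)$ if $\frac12<f<2$, and vanishes otherwise. Hence $\Pi(\tilde u)\le\Pi(u)$.

\noindent{\bf Step 1.} {\sl A Hardy inequality.} Let $\tilde z:=\tilde f^{p-1}z$ and $|t|\le\frac12$. Young's inequality gives $c^\star(\nabla\tilde u)\ge(1+t)\langle\tilde z,\nabla\tilde u\rangle-(1+t)^qc(\tilde z)$. Since $\langle\tilde z,\tilde f\nabla v\rangle=qc(\tilde z)$, it follows that
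\[
\Pi(\tilde u)\ge t\,\langle v\tilde z,\nabla\tilde f\rangle-\big[(1+t)^q-1-qt\big]c(\tilde z)\ge t\,\langle v\tilde z,\nabla\tilde f\rangle-Ct^2v^s .
\]
Choose $t=-\eta(\tilde f-1)$ with $0<\eta\le\frac12$, and let $\Lambda(y):=\int_1^y(\tau-1)\tau^{p-1}d\tau$. The first term on the right becomes $-\eta\langle vz,\nabla\Lambda(\tilde f)\rangle$. Integrating by parts with (\ref{z2}), we get
\[
\int\Pi(\tilde u)\ge\eta(N'-d)\int v^s\Lambda(\tilde f)-\eta N'\int v^r\Lambda(\tilde f)-C\eta^2\int v^s(\tilde f-1)^2 .
\]
On $[\frac12,2]$, $\Lambda(y)$ is comparable to $(y-1)^2$. Also $N'>d$, and $\int v^r(\tilde f-1)^2\le C\eps^2$. Fixing $\eta$ small, we obtain
\begin{equation}\label{hardy}
\int v^s(\tilde f-1)^2\le C\eps^2 .
\end{equation}

\noindent{\bf Step 2.} {\sl Large deviations from $v$ are of higher order.} Let $Z:=\{|f-1|>\frac14\}$ and $w:=(|u-v|-v/4)_+$. By (\ref{hardy}), $\int_Zv^s\le C\eps^2$. By (\ref{z1}) and Young's inequality, $c^\star(\nabla v)\le Cv^s$ and $c^\star(\nabla u)\le2B(u)+Cv^s$. With (\ref{apriori}), this gives
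\[
\int|\nabla w|^p\le C\int_Z\big(|\nabla u|^p+|\nabla v|^p\big)\le C\eps^2 .
\]
As $s>p$, we have $\|\nabla w\|_{L^p}\le C\eps^{2/s}$. If $N>d$, then $w^s\le Cv^s\Theta_{s,1}(f)$, so that (\ref{apriori}) also gives $\|w\|_{L^s}\le C\eps^{2/s}$. The classical Sobolev or Gagliardo--Nirenberg inequality now yields
\[
\int w^r\le C\eps^{2r/s}=C\eps^{2/m}.
\]
On $\{\tilde u\ne u\}$ we have $w\ge(u+v)/6$. This proves the first estimate in (\ref{tr1}).

\noindent{\bf Step 3.} {\sl Conclusion.} We compare (\ref{exp2}) for $u$ and for $\tilde u$. Truncation does not increase the first two terms. It changes the third by at most $C\int_{\{\tilde u\ne u\}}(u^r+v^r)$. This proves the second estimate in (\ref{tr1}). Finally, on $\{\tilde u=u\}\setminus B_R$,
\[
(\sqrt\rho-\sqrt\beta)^2\le Cv^r(\tilde f-1)^2\le CR^{-q}v^s(\tilde f-1)^2 .
\]
So (\ref{tail}) follows from (\ref{hardy}) and (\ref{tr1}). \qed

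\subsection{Rigidity of the optimal map}

\begin{lemma}\label{rigid}
Let $u\in X_0$ satisfy $\int u^r=1$ and $v/3\le u\le3v$. Then $\D(u)\ge0$. For each $R\ge1$ there is a computable $\delta_R\in(0,1]$, depending only on $d,p,r,R$, such that if $\D(u)\le\delta_R$, then some $\beta'\in\M$ satisfies
\[
\int_{B_R}\big(\sqrt\rho-\sqrt{\beta'}\big)^2\le C_R\,\D(u).
\]
\end{lemma}
\pf Write $\D:=\D(u)$. Let $T=\nabla\phi$ be the Brenier map from $\rho$ to $\beta$. By Proposition \ref{known}(iii), $\phi$ is $C^2$. With $A:=D^2\phi$, we have $\rho=\beta(T)\det A$.

\noindent{\bf Step 1.} {\sl The arithmetic-geometric gap.} Since $(s-1)q=r$, Young's inequality gives
\[
c^\star(\nabla u)\ge-\langle u^{s-1}T,\nabla u\rangle-c(u^{s-1}T)=-\frac1s\langle T,\nabla\rho^m\rangle-\rho\,c(T),
\]
with equality when $u=v$ and $T(x)=x$. We integrate by parts with a cutoff at radius $L$. As $\rho^m=\rho^{1/q}u$, the error is at most
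\[
C\Big(\int\rho|T|^q\Big)^{1/q}\Big(L^{-p}\int_{B_{2L}\setminus B_L}u^p\Big)^{1/p}.
\]
It tends to $0$ as $L\to\infty$, because $|x|^{-p}v^p\le Cv^s$ for $|x|\ge1$. Therefore
\[
\int c^\star(\nabla u)-\int c^\star(\nabla v)\ge\frac1s\int\rho^m\tr A-\frac ds\int\beta^m .
\]
Moreover $\int\beta^m=\int\rho^m(\det A)^{1/N}$. With $y:=(\det A)^{1/d}$, we obtain
\begin{equation}\label{amgm}
s\,\D\ge\int\rho^m\,(G+G'),\qquad G:=\tr A-d\,y,\qquad G':=N-d+d\,y-Ny^{d/N}.
\end{equation}
Both $G$ and $G'$ are nonnegative, so $\D\ge0$.

Let $A^\circ:=A-\frac1d(\tr A)I$, and let $\lambda_+$ and $\lambda_-$ be the largest and smallest eigenvalues of $A$. Replace these two by their geometric mean, and apply the arithmetic-geometric inequality to the resulting $d$ numbers. This gives
\begin{equation}\label{gap}
G\ge\big(\sqrt{\lambda_+}-\sqrt{\lambda_-}\big)^2\ge\frac{|A^\circ|^2}{4d\,\tr A}.
\end{equation}

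\noindent{\bf Step 2.} {\sl Local bounds.} Let $Q:=(-2R,2R)^d$ and $x_1\in Q$. Suppose that $T(x_1)\ne0$, and let $x$ lie in the ball of radius $\frac12$ centered at $x_1+T(x_1)/|T(x_1)|$. Monotonicity gives $\langle T(x),x-x_1\rangle\ge|T(x_1)|/2$, and hence $|T(x)|\ge|T(x_1)|/3$. This ball has $\rho$-measure at least $1/C_R$, while $\int\rho|T|^q\le C$. Thus $|T|\le C_R$ on $Q$.

It follows that $1/K\le y\le K$ on $Q$, for some $K=C_R$. Let $\Sigma:=\{x\in Q:\tr A>2dK\}$. On $\Sigma$ we have $G\ge\frac12\tr A$. On $Q\setminus\Sigma$ we have $|A^\circ|^2\le C_RG$, by (\ref{gap}). Since $\rho\ge1/C_R$ on $Q$, (\ref{amgm}) gives
\begin{equation}\label{loc}
\int_Q(G+G')+|\Sigma|+\int_\Sigma|A|+\int_{Q\setminus\Sigma}|A^\circ|^2\le C_R\D .
\end{equation}

\noindent{\bf Step 3.} {\sl The map is close to a homothety.} By (\ref{loc}) and Lemma \ref{korn}, there are $\lambda\in\R$ and $a\in\R^d$ such that $\zeta:=T-\lambda x-a$ satisfies $\int_Q\psi(|\zeta|)\le C_R\D$, where $\psi(t)=\sqrt{1+t^2}-1$. As $\D\le1$ and $T$ is bounded on $Q$, we get $|\lambda|+|a|\le C_R$. Hence
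\begin{equation}\label{zeta}
\sup_Q|\zeta|\le C_R,\qquad\int_Q|\zeta|^2\le C_R\D .
\end{equation}

\noindent{\bf Step 4.} {\sl So is its differential.} Let $Y:=\nabla\zeta=A-\lambda I$, and put $\mathsf s(Y):=(\tr Y)^2-|Y|^2$. We have the identities
\[
(d-1)|Y|^2=\mathsf s(Y)+d|A^\circ|^2,\qquad\mathsf s(Y)=\mathsf s(A)-2(d-1)\lambda\tr A+d(d-1)\lambda^2 .
\]
We use the first on $Q\setminus\Sigma$. We use the second on $\Sigma$, together with $\mathsf s(A)\ge0$. They show that
\[
(d-1)|Y|^2\,1_{Q\setminus\Sigma}\le\mathsf s(Y)+C_RG\quad\mbox{on }Q .
\]
Now $\mathsf s(Y)=\dv[(\tr Y)\zeta-Y\zeta]$ in the sense of distributions. Take $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$, $\chi=1$ on $B_R$ and $|\nabla\chi|\le C$. Then
\[
\int_{Q\setminus\Sigma}\chi^2|Y|^2\le C_R\D+C\int_Q\chi|Y||\zeta| .
\]
The part of the last integral over $\Sigma$ is at most $C_R\D$, by (\ref{loc}) and (\ref{zeta}). To the other part we apply the Cauchy--Schwarz inequality and (\ref{zeta}). We obtain
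\begin{equation}\label{Y}
\int_{B_R\setminus\Sigma}|A-\lambda I|^2\le C_R\D .
\end{equation}

\noindent{\bf Step 5.} {\sl Conclusion.} Since $\lambda_-\le y\le\lambda_+$, we have $|y-\lambda|\le|A-\lambda I|$. If $\delta_R$ is small, then $|B_R\setminus\Sigma|\ge|B_R|/2$, and (\ref{Y}) with $y\ge1/K$ forces $\lambda>0$. If $N>d$, then $G'\ge(y-1)^2/C_R$ on $Q$, so that $|\lambda-1|^2\le C_R\D$. In this case we replace $\lambda$ by $1$, which preserves (\ref{zeta}) and (\ref{Y}).

Thus $\beta'(x):=\lambda^d\beta(\lambda x+a)$ belongs to $\M$. Since $\beta$ is bounded and Lipschitz,
\[
|\rho-\beta'|=|\beta(T)\det A-\beta(\lambda x+a)\lambda^d|\le C_R\big(|\zeta|+|A-\lambda I|\big)\quad\mbox{on }B_R\setminus\Sigma .
\]
On $\Sigma$ we have $|\rho-\beta'|\le C_R$. Hence $\int_{B_R}|\rho-\beta'|^2\le C_R\D$. The lemma follows because $\rho\ge1/C_R$ on $B_R$. \qed

\subsection{Local stability}

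\begin{prop}\label{local}
There are computable $\eps_0,\kappa_0>0$, depending only on $d,p,r$, such that every $u\in X$ with $\int u^r=1$ and $\hel(\rho,\M)<\eps_0$ satisfies
\[
\D(u)\ge\kappa_0\,\hel(\rho,\M)^2 .
\]
\end{prop}
\pf By density we may take $u\in X_0$. By invariance we may assume that $\eps:=\hel(\rho,\M)=\hel(\rho,\beta)$. We may also assume $\D(u)\le\eps^2$, since otherwise there is nothing to prove. We shall choose $R$ large, and then $\eps_0$ small in terms of $R$.

Let $\tilde u$ be as in Lemma \ref{trunc}, and set $\hat u:=\tilde u/\|\tilde u\|_{L^r}$. By (\ref{tr1}), $|\int\tilde u^r-1|\le C\eps^{2/m}$, and each of the three terms of $J(\tilde u)$ is bounded by $C$. So for small $\eps_0$ we have $v/3\le\hat u\le3v$, and
\begin{equation}\label{hat}
\hel(\hat\rho,\rho)\le C\eps^{1/m},\qquad\D(\hat u)\le\D(u)+C\eps^{2/m}\le\delta_R .
\end{equation}
Write $\|\cdot\|_{\rm in}$ and $\|\cdot\|_{\rm out}$ for the $L^2$ norms on $B_R$ and on its complement. Lemma \ref{rigid}, applied to $\hat u$, gives $\beta'\in\M$ such that
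\begin{equation}\label{theta}
\theta:=\big\|\sqrt\rho-\sqrt{\beta'}\big\|_{\rm in}\le C_R\,\D(\hat u)^{1/2}+C\eps^{1/m}\le C_R\,\eps .
\end{equation}

Put $\eps':=\hel(\beta,\beta')$. We have $\|\sqrt\beta-\sqrt{\beta'}\|_{\rm in}\le\eps+\theta$. As both densities have mass one, it follows that
\[
\big\|\sqrt{\beta'}\big\|_{\rm out}^2\le\big\|\sqrt\beta\big\|_{\rm out}^2+2(\eps+\theta),\qquad\mbox{and so}\qquad\eps'\le2\big\|\sqrt\beta\big\|_{\rm out}+C_R\sqrt\eps .
\]
Estimate (\ref{tail}) applies to $\rho$. It also applies to $\beta'$, since $\D((\beta')^{1/r})=0$. Because $m<1$, we can fix $R$ and then $\eps_0$ so that
\[
\big\|\sqrt\rho-\sqrt\beta\big\|_{\rm out}\le\frac\eps8,\qquad\big\|\sqrt{\beta'}-\sqrt\beta\big\|_{\rm out}\le\frac{\eps'}8 .
\]
Then $\eps'\le\eps+\theta+\eps'/8$, whence $\eps'\le2(\eps+\theta)$. By the minimality of $\eps$,
\[
\eps\le\hel(\rho,\beta')\le\theta+\frac\eps8+\frac{\eps+\theta}4,
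\]
that is, $\eps\le2\theta$. With (\ref{hat}) and (\ref{theta}), this gives $\eps^2\le C_R(\D(u)+C\eps^{2/m})$. For small $\eps_0$ the last term is absorbed by the left-hand side. \qed

\subsection{The stability theorem}

\begin{theorem}\label{main}
Let $d\ge2$, $1<p<\infty$ and $p<r<\infty$, with $r\le p^*$ if $p<d$. There is a computable constant $\kappa=\kappa(d,p,r)>0$ such that, for every norm on $\R^d$ and every nonzero $u\in X$,
\[
\kappa\inf_{\bar v\in\M(u)}\Rem(u|\bar v)\ \le\ \delta(u)\ \le\ \frac1\kappa\inf_{\bar v\in\M(u)}\Rem(u|\bar v).
\]
\end{theorem}
\pf We may assume (HN1), and that $u$ is normalized. We first show that
\begin{equation}\label{glob}
\D(u)\ge\kappa_1\,\hel(\rho,\M)^2,\qquad\kappa_1:=\kappa_0\min\{1,\eps_0^2/8\}.
\end{equation}

Suppose that (HN2) holds and that $u$ is Lipschitz with compact support. If $\hel(\rho,\M)<\eps_0$, we apply Proposition \ref{local}. Otherwise, consider the path of Proposition \ref{path} starting at $u$. The function $\tau\mapsto\hel(\rho^\tau,\M)$ is continuous and vanishes at $\tau=1$. So it takes the value $\eps_0/2$ at some $\tau<1$. Then
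\[
\D(u)\ge\D(u^\tau)\ge\kappa_0\eps_0^2/4,
\]
and (\ref{glob}) follows from $\hel^2\le2$. By density and renormalization, (\ref{glob}) holds for all normalized $u$.

A general norm is the limit of norms that satisfy (HN2) and have unit balls of the same volume. For such norms $u$ remains normalized, and the profiles converge to $\beta$ in the Hellinger distance. Translations and dilations are isometries for $\hel$, so both sides of (\ref{glob}) converge. This proves (\ref{glob}) for every norm.

By invariance, assume now that $\hel(\rho,\M)=\hel(\rho,\beta)$. Then (\ref{exp1}) and (\ref{glob}) give
\[
\int B(u)+(N-d)\int v^s\,\Theta_{s,1}(f)\le\D(u)+C\,\hel(\rho,\beta)^2\le C\,\D(u).
\]
Together with (\ref{glob}), this says that $\Rem(u|v)\le C\delta(u)$. Conversely, dropping the last term of (\ref{exp1}) gives $\delta(u)\le C\Rem(u|v)$, with no assumption on the position of $u$. By invariance, the same holds for every $\bar v\in\M(u)$. \qed

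\begin{coro}\label{eucl}
(Euclidean Sobolev inequality.) Let $1<p<d$, and let $S$ be the best constant in $\|\nabla u\|_{L^p}\ge S\|u\|_{L^{p^*}}$ for the Euclidean norm. There is a computable $\kappa(d,p)>0$ such that every nonzero $u\in L^{p^*}$ with $\nabla u\in L^p$ satisfies
\[
\frac{\|\nabla u\|_{L^p}^p}{S^p\|u\|_{L^{p^*}}^p}-1\ \ge\ \kappa\,\inf_{\bar v}\left(\frac{\|\nabla u-\nabla\bar v\|_{L^p}}{\|\nabla u\|_{L^p}}\right)^{\max\{2,p\}}.
\]
The infimum is taken over the functions (\ref{prof}) with $r=p^*$ and $a\in\R$.
\end{coro}
\pf Let $\|u\|_{L^{p^*}}=1$, and call $\delta$ the left-hand side. The infimum is at most $1$, so we may assume $\delta\le1$. We have the elementary inequality
\[
|\xi|^p-|\xi_0|^p-p|\xi_0|^{p-2}\langle\xi_0,\xi-\xi_0\rangle\ge C^{-1}(|\xi|+|\xi_0|)^{p-2}|\xi-\xi_0|^2 .
\]
By Theorem \ref{main}, and by H\"older's inequality if $p<2$, some $\bar v$ therefore satisfies $\|\nabla|u|-\nabla\bar v\|_{L^p}^{\max\{2,p\}}\le C\delta$.

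Changing the sign of $u$ if necessary, we have $t:=\int u_-^{p^*}\le\frac12$. The Sobolev inequality for $u_+$ and $u_-$ gives $t^{p/p^*}+(1-t)^{p/p^*}\le1+\delta$, so that $t\le C\delta$. Hence
\[
\|\nabla u_-\|_{L^p}^p\le S^p\big[1+\delta-(1-t)^{p/p^*}\big]\le C\delta .
\]
Since $\nabla u=\nabla|u|-2\nabla u_-$, the corollary follows. \qed

\subsection{Convergence to equilibrium}

Rates of convergence in $L^1$ for (\ref{pde}) were obtained in \cite{A2,DD2}. Theorem \ref{main} gives control of the gradient as well, uniformly in the time step. We do not claim that the rate below is optimal. Let
\[
\alpha:=\big[1+(p-1)(1-d/N)\big]^{-1}
\]
be the exponent for which self-similar solutions spread like $t^\alpha$.

\begin{theorem}\label{flow}
Assume (HN1) and (HN2). Let $\rho_0\in\Pq$ be a bounded density with $D(\rho_0)<\infty$. For $h>0$, let $\rho_k$ be the minimizer of $(P)$ with datum $\rho_{k-1}$, and put $t:=kh$. Then
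\[
\inf_{\bar v\in\M(u_k)}\Rem(u_k|\bar v)\le
\begin{cases}
C\,\delta(u_0)&\mbox{for all }t\ge0,\\[2pt]
C\,M(\rho_0)\,t^{-\alpha}&\mbox{if }t^\alpha\ge C\,M(\rho_0).
\end{cases}
\]
The same bounds hold for every $L^1$ limit of $\rho_k$ as $h\to0$ and $kh\to t$.
\end{theorem}
\pf By Theorem \ref{main}, it is enough to bound $\delta(u_k)$. Proposition \ref{onestep} applies at each step, and shows that $\sigma_k:=\sigma(\rho_k)$ is nonincreasing. With (\ref{deltasigma}), this gives the first bound.

Put $\sigma_*:=\sigma(\beta)$. H\"older's inequality is an equality in $d\int\beta^m=-\int\langle x,\nabla\beta^m\rangle\le M(\beta)D(\beta)^{1/p}$. Hence $\sigma_*=U(\beta)/M(\beta)$. By (\ref{gibbs}) and scaling, every density in $\Pq$ then satisfies $U(\rho)\le\sigma_*M(\rho)$.

Let $\ell:=\sum_{j\le k}W(\rho_{j-1},\rho_j)$ and $M_0:=M(\rho_0)$. Then $M(\rho_j)\le M_0+\ell$ for $j\le k$. Summing the second inequality in (\ref{three}), we get
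\[
\sigma_k\,\ell\le U(\rho_k)\le\sigma_*(M_0+\ell).
\]
Next, $\sigma_j\ge\sigma_*$ by Theorem \ref{main}. So for $j\le k$,
\[
D(\rho_j)^{1/p}=d\,\sigma_j\,U(\rho_j)^{d/N-1}\ge C^{-1}(M_0+\ell)^{d/N-1}.
\]
Summing the third inequality in (\ref{three}) now gives $(M_0+\ell)^{1/\alpha}\ge t/C$. If $t^\alpha/M_0$ is large enough, we deduce that $\ell\ge\max\{M_0,t^\alpha/C\}$, and
\[
\delta(u_k)\le(1+M_0/\ell)^p-1\le CM_0\,t^{-\alpha}.
\]
The last assertion holds because $\sigma$ is lower semicontinuous for the $L^1$ convergence of probability densities. \qed

\section{Appendix}

Proposition \ref{known} states the results on optimal transportation that we quote. Parts (i) and (ii) are Propositions 2.3, 2.6 and 4.1 of \cite{A}, together with the approximation used in the proof of Theorem 2.8 there. The regularity statement in (ii) is due to Cordero-Erausquin and Otto. In (iii), existence is due to Brenier and McCann \cite{Mc1}, and regularity is the form of Caffarelli's theory given in \cite{CEF}. The two lemmas that follow are elementary.

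\begin{prop}\label{known}
Let $\Omega$ be a ball. In (i) and (ii), assume (HN2).
\begin{enumerate}
\item Let $\rho_0$ be a probability density on $\Omega$ with $0<a\le\rho_0\le b$. Problem $(P)$, restricted to densities on $\Omega$, has a unique minimizer $\rho_1$. It is Lipschitz, $a\le\rho_1\le b$, and the $c$-optimal map $S$ from $\rho_1$ to $\rho_0$ satisfies
\begin{equation}\label{EL}
S(y)-y=h\,\nabla c^\star\big[\nabla F'(\rho_1(y))\big]\quad\mbox{a.e.}
\end{equation}
\item Let $\rho_0$ and $\rho_1>0$ be probability densities on $\Omega$. Call a cost $\bar c$ regular if it is strictly convex and $\bar c,\bar c^{\,\star}\in C^2$. If $S$ is the optimal map from $\rho_1$ to $\rho_0$ for a regular cost, then almost everywhere $\nabla S$ is diagonalizable with positive eigenvalues and $\rho_1=\rho_0(S)\det\nabla S$. Its pointwise divergence is integrable, and for Lipschitz $\xi\ge0$,
\begin{equation}\label{divS}
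\int_\Omega\xi\,(\dv S-d)\le-\int_\Omega\langle S(y)-y,\nabla\xi\rangle\,dy .
\end{equation}
The $c$-optimal map is the limit in $L^2(\rho_1)$ of optimal maps for regular costs.
\item If $\rho$ and $\rho'$ are positive, locally Lipschitz probability densities on $\R^d$, there is a convex $\phi\in C^2(\R^d)$ such that $\nabla\phi$ pushes $\rho$ forward to $\rho'$, and $\rho=\rho'(\nabla\phi)\det D^2\phi$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lsc}
For $\nu\in\Pq$,
\begin{equation}\label{coerc}
0\le-E(\nu)\le C\big(1+M(\nu)^q\big)^m .
\end{equation}
If densities $\rho_j$ converge narrowly to $\nu$ and $M(\rho_j)$ is bounded, then $E(\nu)\le\liminf E(\rho_j)$. If in addition $\nu$ is a density $\rho$ and $E(\rho_j)\to E(\rho)$, then $\rho_j\to\rho$ in $L^1$.
\end{lemma}
\pf For every Borel set $V$, H\"older's inequality gives
\[
\int_V\rho^m\le\Big(\int\rho\,(1+\|x\|^q)\Big)^m\Big(\int_V\beta^m\Big)^{1-m}.
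\]
This proves (\ref{coerc}), and shows that the tails of $\int\rho_j^m$ are uniformly small. On balls, lower semicontinuity is the standard property of convex integrands with $F'(\infty)=0$; see \cite[Proposition 7.7]{Sa}.

For the last assertion, apply lower semicontinuity to $(\rho_j+\rho)/2$. It shows that the nonnegative functions $\big(\frac{\rho_j+\rho}2\big)^m-\frac{\rho_j^m+\rho^m}2$ tend to $0$ in $L^1$. By strict concavity, every subsequence of $(\rho_j)$ has a further subsequence that converges to $\rho$ almost everywhere. Scheff\'e's lemma completes the proof. \qed

\begin{lemma}\label{korn}
Let $Q=(-2R,2R)^d$ with $d\ge2$, let $\phi\in C^2(\overline Q)$, and put $A^\circ:=D^2\phi-\frac1d(\Delta\phi)I$ and $\psi(t):=\sqrt{1+t^2}-1$. There are $\lambda\in\R$ and $a\in\R^d$ such that
\[
\int_Q\psi\big(|\nabla\phi-\lambda x-a|\big)\le C_R\int_Q\psi(|A^\circ|).
\]
\end{lemma}
\pf Call a function $g$ on $Q$ \emph{controlled} if $\int_Q\psi(|g|)\le C_R\int_Q\psi(|A^\circ|)$. The function $\psi$ is convex and $\psi(2t)\le4\psi(t)$. So this property is preserved by sums and, by Jensen's inequality, by integration in one variable against a kernel bounded by $C_R$.

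Fix $\omega\in C_c^\infty(-1,1)$ with $\omega\ge0$ and $\int\omega=1$. Let $K_j$ denote averaging in $x_j$ with weight $\omega$. If $\partial_jg$ is controlled, then so is $g-K_jg$, by the fundamental theorem of calculus. Put $P_i:=\prod_{j\ne i}K_j$ and $g_i:=P_i\partial_i\phi$, which is a function of $x_i$ alone. Since $\partial_j\partial_i\phi=A^\circ_{ij}$ for $j\ne i$, the function $\partial_i\phi-g_i$ is controlled.

Let $\lambda_j:=\int\omega g_j'$. Then
\[
K_j\partial_j^2\phi-\lambda_j=-\int\omega'(x_j)\,(\partial_j\phi-g_j)\,dx_j
\]
is controlled. For $i\neq j$ we have $g_i'=P_i\partial_j^2\phi+P_i(A^\circ_{ii}-A^\circ_{jj})$, and $P_i$ contains the factor $K_j$. Hence $g_i'-\lambda_j$ is controlled. Applying $K_i$, we see that the constant $\lambda_i-\lambda_j$ is controlled too.

Take $\lambda:=\lambda_1$. Then $g_i'-\lambda$ is controlled for every $i$. Therefore so is $g_i-\lambda x_i-a_i$, where $a_i:=K_i(g_i-\lambda x_i)$, and so is $\partial_i\phi-\lambda x_i-a_i$. \qed

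\end{document}
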